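\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\obs}{\mathcal O}
\newcommand{\thin}{\mathbf B_{\mathrm{thin}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{propalph}[theoalph]{Proposition}

\begin{document}

\title[Non-rigidity of smooth open dispersing billiards]{The Marked Length Spectrum does not determine the curvature of smooth open dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

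\begin{abstract}
We study $C^\infty$ billiards formed by $m\ge3$ convex obstacles without eclipse, far apart compared with their radii of curvature. For an open and dense set of such tables, the Taylor series of the curvature at a bouncing point of period two can be replaced by any series with nearby initial coefficients, without changing the length of any periodic orbit. Thus the Marked Length Spectrum does not determine a smooth table even on its trapped set. This disproves the recovery of curvature stated by B\'alint, De Simoi, Kaloshin and Leguil, and yields the sharp replacement: locally, the only spectral constraint on the two curvatures of a period two orbit is the value of its Lyapunov exponent.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider the billiard outside $m\geq3$ strictly convex planar obstacles, none of which meets the convex hull of two others. Periodic orbits are labelled by the obstacles they visit, and their labelled lengths form the \emph{Marked Length Spectrum}. Trapped orbits touch the boundary only in a Cantor set, away from which a smooth table can be modified freely. The meaningful inverse problem for smooth tables is therefore the following.
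\begin{center}\it
Does the Marked Length Spectrum determine a smooth table at the points where trapped orbits bounce? Does it at least determine the curvature there?
\end{center}
We show that both answers are negative, for an open and dense set of tables with distant obstacles.
\medskip

\textbf{Closed systems.} Otal \cite{Ot} and Croke \cite{Cr} proved marked length rigidity for negatively curved surfaces. Finamore--Leguil \cite{FiL} proved it for Sinai billiards with finite horizon, using an enriched spectrum.
\medskip

\textbf{Smooth open billiards.} B\'alint, De Simoi, Kaloshin and Leguil \cite{BDKL} state that the spectrum determines the Lyapunov exponents of periodic orbits and the curvatures at points of period two. Florio--Leguil \cite{FlL} proved that isospectral tables have smoothly conjugate dynamics on their trapped sets, in the sense of Whitney. This confirms the first statement, but does not recover the geometry. We show that the second statement is false.
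\medskip

\textbf{Analytic open billiards.} De Simoi--Kaloshin--Leguil \cite{DKL} recovered generic analytic tables with two symmetries from the spectrum. Without symmetry, Osterman \cite{Os} showed that for three analytic obstacles the spectrum determines the conjugacy class near a homoclinic orbit, and that the spectrum and two obstacles determine the third.
\medskip

\textbf{Non-rigidity.} Li \cite{Li} deformed standard maps while keeping the actions of infinitely many periodic orbits. Here the lengths of all periodic orbits are kept. We use three known ideas. Jets of a billiard map can be adjusted by perturbing several successive reflection points, as in \cite{Be,Ca}. Typical projections of a set of small dimension are injective with H\"older inverse, as in Ma\~n\'e's theorem and \cite{HK}. Smooth data can be fed into an analytic iteration through successive approximations, as in \cite{Mos}.

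\section{Preliminaries}

\subsection{Symbolic coding and Marked Length Spectrum}

A \emph{table} is the complement of compact convex sets $\obs_1,\dots,\obs_m\subset\R^2$, $m\ge3$, with $C^\infty$ boundaries of positive curvature $\cK$, satisfying the non-eclipse condition above. We identify it with its support function $g$, defined on a union of $m$ circles, and use the $C^\infty$ topology. With $\nu(s)=(\cos s,\sin s)$, the boundary is $\gamma=g\nu+g'\nu'$, and its radius of curvature is $R=g+g''$.

Let $h(s,s')=|\gamma(s)-\gamma(s')|$. Let $\varphi$ be the angle of reflection and $r=R\sin\varphi$. The billiard map $F(s,r)=(s',r')$ is given by $r=-\partial_1h$, $r'=\partial_2h$. It is reversed by $I(s,r)=(s,-r)$. Distances are taken in the maximum norm.

Let $\Sigma$ be the set of $\omega\in\{1,\dots,m\}^\Z$ with $\omega_k\ne\omega_{k+1}$ for all $k$. Let $T$ be the shift and $\bar\omega_k=\omega_{-k}$. Each $\omega$ is the itinerary of a unique point $x(\omega)=(s(\omega),r(\omega))$, see \cite{Mor}, and $x(\bar\omega)=Ix(\omega)$. A \emph{cylinder of depth $J$} is obtained by fixing the symbols on $[-J,J]$. The Marked Length Spectrum $\cL$ assigns to each periodic word the length of its orbit. Tables with the same $\cL$ are \emph{isospectral}.

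We write $\alpha\in\Sigma$ for the sequence of period two with $\alpha_0=1$, $\alpha_1=2$. Its bouncing points are $A\in\partial\obs_1$ and $B\in\partial\obs_2$, with parameters $s_A$ and $s_B$. We put $\ell=|A-B|$, and let $\lambda\in(0,1)$ be the contracting eigenvalue of $DF^2$ at this orbit.

\subsection{Basic facts on chaotic billiards}\label{s:facts}

Let $\ell_{\min}$ be the least distance between obstacles and $\cK_{\min}$ the least curvature. Fix $\theta$ with $(1+2\ell_{\min}\cK_{\min})^{-1}<\theta<1$. The following standard facts hold uniformly in a $C^5$ neighborhood of the table; see \cite{CM,Mor} and \cite[\S1.2]{BDKL}.

On trapped orbits $\cos\varphi\ge c>0$. For $J\geq1$ and $\omega_0=\omega'_0$,
\begin{align}
|x(\omega)-x(\omega')|&\le C\theta^J&&\text{if $\omega,\omega'$ agree on $[-J,J]$},\label{e:up}\\
|x(\omega)-x(\omega')|&\ge \theta^{c_0J}&&\text{otherwise},\label{e:low}
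\end{align}
with $C,c_0\geq1$. The first bound holds because dispersing wave fronts expand at least by the factor $1+2\ell_{\min}\cK_{\min}$ per collision. The second holds because $F^{\pm1}$ are Lipschitz near the trapped set.

Along a trapped orbit with free paths $\ell_k$, use the variables $z_k=R_k\cos\varphi_k\,ds_k$. The Hessian of the length $\sum h(s_k,s_{k+1})$ is then
\[
(\mathcal Jz)_k=\frac{z_{k-1}+z_k}{\ell_{k-1}}+\frac{z_k+z_{k+1}}{\ell_k}+\frac{2\cK_k}{\cos\varphi_k}z_k .
\]
It is diagonally dominant, so it has a bounded inverse on $\ell^\infty$ whose entries decay exponentially off the diagonal. Tangent vectors along the orbit are the solutions of $\mathcal Jz=0$. These are $z_k=a\xi_k+b\eta_k$, where $\xi_0=\eta_0=1$ and
\begin{equation}\label{e:jac}
-\theta\le\xi_{k+1}/\xi_k\le-c,\qquad-\theta\le\eta_{k-1}/\eta_k\le-c,\qquad c\le\xi_k\eta_k\le C.
\end{equation}
In particular the $z_k$ are pairwise independent linear forms in $(a,b)$.

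\section{Statement of the results}

\subsection{Non-rigidity on the trapped set}

Let $\thin$ be the open set of tables with
\begin{equation}\label{e:thin}
1+2\ell_{\min}\cK_{\min}>(m-1)^4 .
\end{equation}
For three obstacles this reads $\ell_{\min}\cK_{\min}>15/2$. Below, $\cK^{(i)}$ is the $i$-th derivative of the curvature in arclength.

\begin{theoalph}\label{t:main}
There is an open and dense set $\mathbf B^*\subset\thin$ such that each $\mathcal D\in\mathbf B^*$ has the following property, for some $d\in\mathbb N$ and $\epsilon>0$. Let $(a_i)_{i\ge0}$ be any real sequence with $|a_i-\cK^{(i)}(A)|<\epsilon$ for $i\le d$. Then there is a $C^\infty$ table $\widetilde{\mathcal D}\in\thin$, isospectral to $\mathcal D$, whose curvature at the corresponding point $\widetilde A$ satisfies
\[
\widetilde\cK^{(i)}(\widetilde A)=a_i\qquad\text{for all }i\ge0 .
\]
\end{theoalph}

\subsection{The case of period two orbits}

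The next statement says exactly what the spectrum retains of the two curvatures.

\begin{coralph}\label{c:hyp}
Let $\mathcal D\in\mathbf B^*$. Near $(\cK(A),\cK(B))$, the set of pairs of curvatures at the orbit $(12)$ of tables isospectral to $\mathcal D$ coincides with the hyperbola
\begin{equation}\label{e:hyp}
\{(X,Y):\ 4\lambda(1+\ell X)(1+\ell Y)=(1+\lambda)^2\}.
\end{equation}
In particular, $\mathcal D$ belongs to a continuum of isospectral tables whose labelled sets of trapped bouncing points are pairwise non-isometric.
\end{coralph}

The constraint \eqref{e:hyp} comes from the following corrected form of \cite[Theorem A]{BDKL}, which does not need \eqref{e:thin}. For analytic tables it is implicit in the normal forms of \cite{DKL,Os}.

\begin{propalph}\label{p:asym}
For every table there are $\cL^\infty\in\R$ and $C>0$, independent of the parity of $n$, such that
\[
\cL(32(12)^n)-(n+1)\cL(12)-\cL^\infty=-C\lambda^n(1+o(1)).
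\]
\end{propalph}

\begin{remark}
In \cite{BDKL} the constant depends on the parity of $n$, and Corollary C there recovers the curvatures from the ratio of its two values. The discrepancy comes from \cite[Lemma 5.3]{BDKL} (arXiv numbering), where the angle of reflection is identified with the angular position on the osculating circle. To test that lemma, leave $A$ at a small angle $\psi$. The free path increases by $\frac\ell2(1+\ell\cK(B))\psi^2+O(\psi^3)$, which does not involve $\cK(A)$, whereas the formula of the lemma does.
\end{remark}

\begin{remark}
Since $\mathbf B^*$ is open, it contains analytic tables. However, $\widetilde{\mathcal D}$ is only smooth, and we do not settle rigidity within the analytic class. Nor do we construct continuous isospectral deformations. We do not know whether \eqref{e:thin} can be removed.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{s:sep} introduces separated tables. Section \ref{s:lin} solves the linearized problem, and Section \ref{s:step} gives the inductive step. The results above are proved in Section \ref{s:end}.

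\section{Separation of the bouncing points}\label{s:sep}

\subsection{Idea of the construction}

Suppose that different deep cylinders bounce on disjoint arcs, up to time reversal. Then each cylinder has its own piece of mirror, which can be adjusted independently. With $d+1$ consecutive mirrors we can cancel an error in the lengths to order $d$, and leave a much smaller error for deeper cylinders.

The difficulty is to keep the arcs disjoint at all depths without changing the spectrum. We use almost isospectral perturbations which move bouncing points at a speed depending on the angle of reflection. Since the trapped set is thin, a random combination of them separates much deeper cylinders.

Until Subsection \ref{s:two}, fix $g^0\in\thin$ and choose $\theta<(m-1)^{-4}$ as in Subsection \ref{s:facts}. Then
\[
\theta<1/16,\qquad\beta:=\frac{4\log(m-1)}{\log(1/\theta)}<1 .
\]
Fix a $C^5$ ball $\cV\subset\thin$ around $g^0$ on which the facts of Subsection \ref{s:facts} are uniform. All tables lie in $\cV$.

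\subsection{Separated tables}

We call $\omega,\omega'$ \emph{$J$-distinct} if $\omega_0=\omega_0'$ and $\omega'$ agrees on $[-J,J]$ with neither $\omega$ nor $\bar\omega$. A table is \emph{$(J,\delta)$-separated} if $|s(\omega)-s(\omega')|\ge\delta$ for all $J$-distinct pairs. For a family of tables $g_t$, write $\Delta_t=s_t(\omega)-s_t(\omega')$.

\begin{lemma}\label{l:excl}
Let $t$ range over a cube $|t_i|\le\varepsilon$, and let $s_t(\omega)$ be $C^1$ in $t$. Let $0<\delta\le\theta^J$ and $\chi>0$. Suppose that for each $J$-distinct pair either $|\Delta_t|>3\delta$ for all $t$, or there is $i$ with $|\partial_{t_i}\Delta_t|\ge\chi$ for all $t$. If $\delta^{1-\beta}\le c\,\varepsilon\chi$, with $c=c(\cV)>0$, then some $g_t$ is $(J,\delta)$-separated.
\end{lemma}

\begin{proof}
Let $J'\ge J$ be minimal with $C\theta^{J'}\le\delta$, where $C$ is the constant in \eqref{e:up}. Choose a representative in each cylinder of depth $J'$. There are at most $m(m-1)^{4J'}\le C'\delta^{-\beta}$ pairs of $J$-distinct representatives. For each, by Fubini, $|\Delta_t|\le3\delta$ holds on a proportion at most $3\delta/(\varepsilon\chi)$ of the cube. Some $t$ avoids all these sets, and \eqref{e:up} concludes.
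\end{proof}

\begin{lemma}\label{l:qual}
Given $g$ and $J$, there is a finite-dimensional space of trigonometric polynomials containing arbitrarily small $v$ such that $g+v$ is $(J,\delta)$-separated for some $\delta>0$.
\end{lemma}

\begin{proof}
Let $e_k$ be the unit vector from $\gamma(s_k)$ to $\gamma(s_{k+1})$. The first variation of the length in the direction $v$ is
\[
\sum_k v(s_k)\langle\nu(s_k),e_{k-1}-e_k\rangle+\sum_k\frac{v'(s_k)}{R(s_k)}\,\partial_{s_k}\sum_i h(s_i,s_{i+1}).
\]
Take its gradient along the orbit of $\omega$ and apply the inverse Hessian. The second sum contributes only $-v'(s_0)/R(s_0)$ to the variation of $s(\omega)$. So this variation has the form
\[
\sum_k\big(b_k\,v'(s_k)/R(s_k)+\tilde b_k\,v(s_k)\big),
\]
with summable coefficients. For $k\ne0$, $b_k$ is a positive multiple of $(\mathcal J^{-1})_{0k}$, the factor being independent of $k$. Hence $b_k=b\xi_k$ for $k>0$ and $b_k=b\eta_k$ for $k<0$, with $b>0$.

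Take a $J$-distinct pair with $s(\omega)=s(\omega')$, and denote the coefficients for $\omega'$ by $b'_k$. After exchanging or reversing the sequences, $|b_1|$ is the largest of $|b_{\pm1}|,|b'_{\pm1}|$. The point $s_1=s(T\omega)$ differs from $s(\omega)$. It also differs from $s(T^{\pm1}\omega')$, since otherwise the two orbits share a segment and $\omega'\in\{\omega,\bar\omega\}$. Moreover $b_1$ and $b_{-1}$ have the same sign. By \eqref{e:jac}, the total coefficient of $v'(s_1)/R(s_1)$ in the variation of $s(\omega)-s(\omega')$ has modulus at least
\[
|b_1|\big(1-4\theta/(1-\theta)\big)>0 .
\]
The derivative of a measure with an atom is not a measure. So this variation is a nonzero functional of $v$, and it is nonzero on some trigonometric polynomial.

The set of such pairs is compact, and the functional depends continuously on the pair and on the table. Thus finitely many polynomials give a family satisfying the alternative of Lemma \ref{l:excl} on all small cubes, with a fixed $\chi$ and all small $\delta$.
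\end{proof}

\subsection{Regular tables}

Given a table and $n>0$, an \emph{$n$-function} is a uniformly bounded family $f=(f_\omega)_{\omega\in\Sigma}$ with the following properties.
\begin{itemize}
\item Each $f_\omega$ is a holomorphic function of $s$, of $(s,s')$, or of $(s,r)$. It is defined on the polydisc of radius $\theta^n$ centered at $s(\omega)$, at $(s(\omega),s(T\omega))$, or at $x(\omega)$, respectively.
\item If $\omega,\omega'$ agree on $[-2n,2n]$, then $f_\omega=f_{\omega'}$ on the common domain.
\end{itemize}
We write $\|f\|_n$ for the supremum norm. An $n$-function restricts to an $n'$-function for $n'>n$. It is \emph{real} if it is real at real points. In the three cases, it is \emph{symmetric} if
\[
v_{\bar\omega}=v_\omega,\qquad H_{\overline{T\omega}}(s',s)=H_\omega(s,s'),\qquad u_{\bar\omega}\circ I=-u_\omega .
\]
A family $v$ of functions of $s$ is \emph{neutral} if $v_\alpha=0$ and $v'_{T\alpha}(s_B)=0$.

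Put $\rho=\theta^N$ and $C_0=\|g^0\|_{C^5}+1$, and let $0<\delta\le\rho^6$. A table $g$ is \emph{$(N,\delta)$-regular} if it is $(10N,\delta)$-separated and there is a real symmetric $N$-function $(g_\omega)$, with derivatives of order at most $5$ bounded by $C_0$, such that $g=g_\omega$ on the real $\delta$-neighborhood of $s(\omega)$. This property persists when $\delta$ is decreased.

\smallskip\noindent\textbf{Convention.} We write $Y\lesssim Y'$ if $Y\le\rho^{-c}Y'$ for all large $N$, where $c$ depends only on $\cV$. The threshold for $N$ may depend on auxiliary parameters, such as $M,d,\zeta,k$ below, but not on the regular table or on $\delta$. The exponent $c$ does not depend on these parameters.
\smallskip

For a regular table, $g_\omega$ and $g_{T\omega}$ define holomorphic functions $h_\omega$, maps $F_\omega$, and the functions $\sin\varphi=r/R_\omega(s)$ and $\cos\varphi$. We identify functions of $(s,s')$ and of $(s,r)$ through $F_\omega$, and write $(u\circ F)_\omega=u_{T\omega}\circ F_\omega$. Let $h^v$ be the length function defined by $(g_\omega+v_\omega)$. Its first variation is
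\[
\dot h[v]=(v'\sin\varphi-v\cos\varphi)\circ F-v'\sin\varphi-v\cos\varphi .
\]
We will study the operator
\begin{equation}\label{e:A}
\cA(v,u):=\dot h[v]+u\circ F-u=\tilde u\circ F-\tilde u-2v\cos\varphi,
\end{equation}
where $\tilde u:=u+v'\sin\varphi-v\cos\varphi$. It commutes with time reversal. So a solution of $\cA(v,u)=f$, with $f$ symmetric, can be made symmetric by averaging.

\section{The linearized problem}\label{s:lin}

In this section $g$ is $(N,\delta)$-regular and $N$ is large. Center the coordinates along an orbit and rescale them by a factor at most $\rho$. Then any fixed iterate of $F$, and $\cos\varphi$, have bounded jets. Bounds on polynomials below refer to such rescaled coordinates.

\subsection{Correcting an error}

\begin{lemma}\label{l:per}
Fix a periodic orbit, one of its points, and $d$. For any $d$-jets $f$ along the orbit, the equation $\tilde u\circ F-\tilde u-2v\cos\varphi=f$ has a solution in $d$-jets along the orbit. It is linear in $f$, with a bound depending only on $d$ and the period. The jet $v$ is zero except at the chosen point, where it has only terms of even degree. If $f$ has no terms of degree less than $j$, neither do $v$ and $\tilde u$.
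\end{lemma}

\begin{proof}
We solve degree by degree. In degree $j$ the equation is $U_{k+1}-U_k-q_kz_k^j=f_k$. Here $U_k,f_k$ are homogeneous polynomials in $(a,b)$, and $q_k$ is a nonzero multiple of the $j$-th coefficient of $v$ at the $k$-th point. One period acts by $(a,b)\mapsto(\Lambda a,b/\Lambda)$, with $|\Lambda|\le\theta^2$. So the only obstruction is the sum, over a period, of the coefficients of $(ab)^{j/2}$, for $j$ even. Number the chosen point $0$. The monomial $(ab)^{j/2}$ occurs in $z_0^j=(a+b)^j$, so a choice of $q_0$ removes the obstruction.
\end{proof}

\begin{prop}\label{p:lin}
Given $M\geq1$ and $0<\zeta\le1$, there is $d$ with the following property. Let $2N\le n\le5N$, and let $f$ be a symmetric $n$-function of $(s,s')$. There are symmetric $(n+\zeta N)$-functions $v,u$, linear in $f$ and real if $f$ is real, such that $v$ is neutral and
\begin{gather}
\|f-\cA(v,u)\|_{n+2\zeta N}\le\rho^M\|f\|_n,\label{e:lin}\\
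\sup|v_\omega|+\sup|u_\omega|\lesssim\max_{|k|\le d+3}\sup|f_{T^k\omega}|.\label{e:loc}
\end{gather}
\end{prop}

\begin{proof}
Rescale by $\theta^n$, and take $d$ with $\zeta d>M$. First apply Lemma \ref{l:per} to the orbit of $\alpha$, with chosen point $T\alpha$. Use the resulting polynomials on the cylinders of depth $2n+1$ around $\alpha$ and $T\alpha$, and zero elsewhere. After subtracting their image under $\cA$, we may assume that $f_\alpha$ and $f_{T\alpha}$ have zero $d$-jets, and that $f_\omega$ depends on the cylinder $Z(\omega)$ of depth $2n+2$ containing $\omega$.

Choose a base sequence $\omega_Z$ in each such cylinder, including $\alpha$ and $T\alpha$ among the choices. For $j\le d$, the powers $z_0^j,\dots,z_j^j$ form a basis of the homogeneous polynomials of degree $j$, uniformly, by \eqref{e:jac} and Vandermonde's formula. Solving degree by degree, we find polynomials $v_{Z,k}(s)$, bounded by $C_d\sup|f_{\omega_Z}|$, such that
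\begin{equation}\label{e:jet}
f+2\sum_{k=0}^d(v_{Z,k}\cos\varphi)\circ F^k\quad\text{has zero $d$-jet at }x(\omega_Z).
\end{equation}
Define
\[
v_\omega=\sum_{k=0}^dv_{Z(T^{-k}\omega),k},\qquad(\psi_k)_\omega=-2v_{Z(T^{-k}\omega),k}\cos\varphi,\qquad\tilde u=\sum_{k=0}^d\sum_{i=0}^{k-1}\psi_k\circ F^i .
\]
By \eqref{e:A}, $\cA(v,u)=\sum_k\psi_k\circ F^k$. Thus $f-\cA(v,u)$ is the function in \eqref{e:jet}. The points of a cylinder lie within $C\theta^{2n}\le C\theta^{n+2\zeta N}$ of $x(\omega_Z)$. Taylor's formula bounds the remainder by $C_d\rho^{2\zeta(d+1)}\|f\|_n$, which gives \eqref{e:lin}.

The families $v,u$ depend on the symbols in $[-2n-d-3,2n+d+3]$, so they are $(n+\zeta N)$-functions. The formulas give \eqref{e:loc}. This includes the first step: a sequence in one of the two cylinders used there determines, together with its shift, both $f_\alpha$ and $f_{T\alpha}$. The second step contributes nothing to $v_\alpha$ and $v_{T\alpha}$, so $v$ is neutral. Finally we symmetrize, which preserves all these properties.
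\end{proof}

\subsection{Moving the bouncing points}

We will see that if $\cA(v,u)$ is small, then the perturbation $v$ moves $s(\omega)$ at a speed close to
\[
V_u(\omega):=\partial_ru_\omega(x(\omega)).
\]
The next statement makes this speed depend on $r^2$.

\begin{prop}\label{p:tilt}
Let $M\geq1$. For each cylinder $Z$ of depth $4N$ there are real symmetric $3N$-functions $v,u$, of norm $\lesssim1$, such that $v$ is neutral and $\|\cA(v,u)\|_{4N}\le\rho^M$. Moreover, for $\omega,\omega'\in Z$,
\begin{equation}\label{e:tilt}
|V_u(\omega)-V_u(\omega')|\ge|r(\omega)^2-r(\omega')^2|-\rho^{-c}|s(\omega)-s(\omega')|-\rho^M,
\end{equation}
where $c=c(\cV)$.
\end{prop}

\begin{proof}
Let $M'=M+c'$, with $c'=c'(\cV)$ large. Let $d$ be given by Proposition \ref{p:lin} for $M'$ and $\zeta=1$, and put $P=d+4$.

\emph{Step 1: a model sequence.} We find $\omega^*\in\Sigma$ and $Q\in[3N,3N+12P]$ such that:
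\begin{itemize}
\item[(a)] $\omega^*$ agrees on $[-Q-P,Q+P]$ with the sequences in $Z$;
\item[(b)] distinct elements of $\mathcal E=\{T^k\omega^*,\overline{T^k\omega^*}:|k|\le P\}$ differ on $[-Q,Q]$.
\end{itemize}
Fix $\omega\in Z$ and put $S=[-3N-P,3N+P]$. If $\omega$ has a period at most $4P$ on $S$, let $\omega^*$ be its periodic extension and $Q=3N$. We call this the \emph{periodic case}.

Otherwise put $Q_1=3N+10P$, and consider any sequence $\omega^*$ equal to $\omega$ on $S$. Its shifts $T^k\omega^*$, $|k|\le P$, differ on $[-Q_1,Q_1]$. If $T^k\omega^*$ and $\overline{T^{k'}\omega^*}$ agree there, then $\omega^*_i=\omega^*_{2o-i}$ for $|i|\le Q_1-P$, with center $o=(k+k')/2$. This center is an integer, because adjacent symbols differ. It is unique, because two centers would give a period at most $4P$ on $S$.

If $\omega_i=\omega_{2o-i}$ for some $|o|\le P$ and all $|i|\le Q_1+P$, let $\omega^*$ be symmetric about $o$ and equal to $\omega$ on $[o,\infty)$, and take $Q=Q_1$. If there is no such $o$, take $\omega^*=\omega$ and $Q=Q_1+2P$. In all cases (a) and (b) hold. Unless $\omega^*\in\{\alpha,T\alpha\}$, the cylinders of depth $Q$ around $\mathcal E$ contain neither $\alpha$ nor $T\alpha$.

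\emph{Step 2: leading terms.} Along the orbit of $\omega^*$, we solve
\[
U_{k+1}-U_k=q_kz_k^j
\]
for $j=2$ or $j=3$. We want $U_0$ to be nonzero on $(a,b)=(1,-1)$, which is the direction of $\partial_r$ at time $0$. We also want to respect the symmetries of $\omega^*$. These are translations, and reflections $k\mapsto2o-k$ with $o\in\Z$.

Suppose that $\omega^*\ne\overline{\omega^*}$, and take $j=2$. There is a sequence $\sigma_k\in\{0,\pm1\}$ with $\sigma_0=\sigma_1=1$, invariant under these translations, and such that $\sigma_{2o+1-k}=-\sigma_k$ for these reflections. Indeed, $0$ is not a center. Set
\[
q_k=\frac{\sigma_{k+1}-\sigma_k}{\xi_k\eta_k},\qquad U_k=-a^2\sum_{i\ge k}q_i\xi_i^2+b^2\sum_{i<k}q_i\eta_i^2+2ab\,\sigma_k .
\]
By \eqref{e:jac}, $|U_0(1,-1)+2|\le4\sum_{i\ge1}\theta^{2i}<1$.

Suppose that $\omega^*=\overline{\omega^*}$, and take $j=3$. All symmetries now preserve parity. Let $(q_k)$ be the indicator of the odd integers if $\omega^*=\alpha$, and of the even integers otherwise. Set
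\[
U_k=-\sum_{i\ge k}q_i(a^3\xi_i^3+3a^2b\,\xi_i^2\eta_i)+\sum_{i<k}q_i(3ab^2\xi_i\eta_i^2+b^3\eta_i^3).
\]
Then
\[
U_0(1,-1)=\sum_{i\ge0}q_i\xi_i^2(3\eta_i-\xi_i)+\sum_{i<0}q_i\eta_i^2(3\xi_i-\eta_i).
\]
All nonzero terms have the same sign, so this is bounded away from zero.

In both cases the solution is invariant under the translations. A reflection exchanges the stable and unstable parts of $z_k$, preserves $(q_k)$, and sends $U_k$ to $-U_{2o+1-k}$.

\emph{Step 3: higher order terms.} Rescale by $\rho$. Regard $U_k$ and $q_kz_k^j$ as the leading terms of $\tilde u$ and $2v\cos\varphi$ at $T^k\omega^*$. We complete them to bounded jets solving $\cA(v,u)=0$ to order $M'$. In the periodic case use Lemma \ref{l:per}, with chosen point $T\alpha$ if the orbit is that of $\alpha$. Otherwise, propagate $\tilde u$ from time $0$ by the equation, for $|k|\le3P+1$.

If two of the sequences $T^k\omega^*$, $|k|\le P$, possibly equal, are reverses of each other, or if we are in the periodic case and the orbit is reversible, average with the reflected solution. By Step 2 this keeps the leading terms. Otherwise, define the jets at the reversed sequences by symmetry.

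We now have symmetric Taylor polynomials for $(v,u)$ at the points of $\mathcal E$. By (b), we can use them on the cylinders of depth $Q$ around these points, and zero elsewhere. This defines real symmetric $2N$-functions $v_0,u_0$ of norm $\lesssim1$, with $v_0$ neutral.

Let $f=\cA(v_0,u_0)$. By (a), for $\omega\in Z$ and $|k|\le d+3$, the function $f_{T^k\omega}$ has zero $M'$-jet at a point within $C\rho^3$ of its center. So it is $\lesssim\rho^{M'}$ on its polydisc of radius $\rho^2$. Let $(v_1,u_1)$ be given by Proposition \ref{p:lin} for $f$, with $n=2N$, and put $(v,u)=(v_0-v_1,u_0-u_1)$. Then $\|\cA(v,u)\|_{4N}\le\rho^M$. By \eqref{e:loc}, $|V_{u_1}|\le\rho^M/2$ on $Z$.

On $Z$, $u_0$ is a single polynomial. The term $v'\sin\varphi$ in \eqref{e:A} is linear in $r$, and $v$ vanishes at $s(\omega^*)$. So Step 2 gives $|\partial_r^ju_0|\ge c\rho^{-j}$ within distance $C\rho^3$ of $x(\omega^*)$. If $j=2$, integration in $r$ gives \eqref{e:tilt}. If $j=3$, then $r(\omega^*)=0$ and $u_0$ is odd in $r$. Hence
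\[
|\partial_ru_0(s,r)-\partial_ru_0(s,r')|\ge\tfrac12c\rho^{-3}|r^2-r'^2|,
\]
which again gives \eqref{e:tilt}.
\end{proof}

\section{The inductive step}\label{s:step}

\subsection{Conjugacies}

A \emph{conjugacy} is a family of holomorphic maps $\Phi_\omega$ of $(s,r)$, $C^1$-close to the identity, together with functions $X_\omega$ such that $\Phi_\omega^*(r\,ds)-r\,ds=dX_\omega$. It is \emph{symmetric} if $\Phi_{\bar\omega}\circ I=I\circ\Phi_\omega$ and $X_{\bar\omega}\circ I=-X_\omega$.

The \emph{graph} of $H_\omega(s,s')$ is the set of pairs $x=(s,-\partial_1H_\omega)$, $x'=(s',\partial_2H_\omega)$. Suppose that $H$ has bounded second derivatives. We define $(\Phi_*H)_\omega$ as the function whose graph is the image of the graph of $H_\omega$ under $\Phi_\omega\times\Phi_{T\omega}$, with value
\begin{equation}\label{e:push}
(\Phi_*H)_\omega(\tilde s,\tilde s')=H_\omega(s,s')+X_{T\omega}(x')-X_\omega(x).
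\end{equation}
Here $\tilde s,\tilde s'$ are the positions of the images of $x,x'$. This operation is compatible with composition and with symmetry. If $H$ depends on a parameter $t$, differentiating \eqref{e:push} at fixed $(\tilde s,\tilde s')$ gives
\begin{equation}\label{e:var}
\partial_t(\Phi_*H)(\tilde s,\tilde s')=(\partial_tH)(s,s').
\end{equation}

A small family $u$ generates a conjugacy $\Phi^u\colon(s,r)\mapsto(\tilde s,\tilde r)$ by
\[
s=\tilde s+\partial_ru(\tilde s,r),\qquad\tilde r=r+\partial_su(\tilde s,r),\qquad X=u(\tilde s,r)-r(s-\tilde s).
\]
It is symmetric if $u$ is. Let $2N\le n<n+\zeta N\le5N$. Suppose that $\|H-h\|_n$, $\|u\|_n$, $\|v\|_n$ and $\|w\|_n$ are at most a sufficiently large fixed power of $\rho$. Taylor's formula and Cauchy's estimates give
\begin{align}
\|\Phi^u_*H-H-(u\circ F-u)\|_{n+\zeta N}&\lesssim\|u\|_n(\|u\|_n+\|H-h\|_n),\label{e:q1}\\
\|h^{v+w}-h^v-\dot h[w]\|_{n+\zeta N}&\lesssim\|w\|_n(\|v\|_n+\|w\|_n).\label{e:q2}
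\end{align}
For \eqref{e:q1}, note that $H(s,s')+r(s-\tilde s)-r'(s'-\tilde s')$ equals $H(\tilde s,\tilde s')$ up to quadratic terms.

We also use the following \emph{shadowing property}. If $\|v\|_{5N}$ is at most a large fixed power of $\rho$, the equations
\[
\partial_2h^v_{T^{-1}\omega}\big(y(T^{-1}\omega),y(\omega)\big)+\partial_1h^v_\omega\big(y(\omega),y(T\omega)\big)=0
\]
have a unique solution $y=s^v$ in the ball $\sup_\omega|y(\omega)-s(\omega)|\le\rho^6$. It depends holomorphically on $v$. Any $y$ in this ball which solves the equations with error $e$ is within $Ce$ of $s^v$. In particular $|s^v-s|\lesssim\|v\|_{5N}$. All this follows from the contraction principle, since on this ball the derivative of the equations is close to the invertible Hessian of Subsection \ref{s:facts}.

\begin{lemma}\label{l:corr}
There is $c_1=c_1(\cV)$ such that the following holds for each integer $M\geq1$ and large $N$. Let $H,v$ be symmetric, with $\|H-h\|_{4N},\|v\|_{3N}\le\rho^{c_1}$, and put $e=\|H-h^v\|_{4N}$. Then there are a neutral symmetric $5N$-function $w$ and a symmetric conjugacy $\Psi$, whose components are $5N$-functions, such that
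\[
\|w\|_{5N}+\|\Psi-\mathrm{id}\|_{C^1}\lesssim e,\qquad\|\Psi_*H-h^{v+w}\|_{5N}\le\rho^Me .
\]
They depend holomorphically on $(H,v)$ and are real for real data.
\end{lemma}

\begin{proof}
Take $\zeta=1/(2M)$. Apply Proposition \ref{p:lin}, with exponent $2$, to $f=H-h^v$, and call the result $(v_1,u_1)$. Replace $v$ by $v+v_1$ and $H$ by $\Phi^{-u_1}_*H$. By \eqref{e:q1} and \eqref{e:q2}, the new error is $f-\cA(v_1,u_1)$ plus a term $\lesssim\rho^{c_1}\|f\|$. For $c_1$ large, the error is thus multiplied by at most $\rho$, while the level $n$ increases by $2\zeta N$. Repeat this $M$ times. The sizes of the corrections decrease geometrically.
\end{proof}

\subsection{Passing to a smaller scale}

For an integer $k\ge5$ put $K=K(k)=C_1k$, where $C_1$ is a large integer depending only on $\cV$. Given $N$ and $\delta$, set
\begin{equation}\label{e:par}
\tau=\rho^{10c_0K},\qquad\varepsilon=\delta^{k+1}\tau^5,\qquad\tilde\delta=\varepsilon^{3/(1-\beta)} .
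\end{equation}
The next proposition changes $g$ in $C^5$, and the bounds on $g_\omega$, by at most $\rho$. We apply it only to tables which satisfy $g\in\cV$ and the bound $C_0$ with a fixed margin. The sum of all changes will be smaller than this margin.

\begin{prop}\label{p:step}
Given $k\geq5$ and $M$, the following holds for large $N$. Let $g$ be $(N,\delta)$-regular. Let $H,v^0$ be real symmetric $2N$-functions with
\[
\|H-h\|_{2N}+\|v^0\|_{2N}\le\varepsilon^2 .
\]
Then there are a real symmetric $5N$-function $v$, a real symmetric conjugacy $\Theta$ whose components are $5N$-functions, and a $(KN,\tilde\delta)$-regular table $\tilde g$, such that $v-v^0$ is neutral, $\tilde g_\omega=g_\omega+v_\omega$, and
\[
\|v\|_{5N}+\|\Theta-\mathrm{id}\|_{C^1}\lesssim\varepsilon,\qquad\|\tilde g-g\|_{C^k}\le\rho,\qquad\|\Theta_*H-h^v\|_{5N}\le\rho^M .
\]
\end{prop}

\begin{proof}
We may increase $M$ so that $\rho^M\le\tau^5$. Since $C_1$ is large, $\tau$ is smaller than each fixed power of $\rho$ needed below.

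\emph{Step 1: a family of solutions.} Let $(v_Z,u_Z)$ be given by Proposition \ref{p:tilt}. The number of cylinders $Z$ of depth $4N$ is $\lesssim1$. For complex $t=(t_Z)$ with $|t_Z|<2\varepsilon$, put
\[
u_t=\sum t_Zu_Z,\qquad v_t=v^0+\sum t_Zv_Z,\qquad H_t=\Phi^{-u_t}_*H .
\]
By \eqref{e:q1} and \eqref{e:q2},
\[
\|H_t-h^{v_t}\|_{4N}\lesssim\varepsilon^2+\varepsilon\rho^M\le2\varepsilon\tau^5 .
\]
Lemma \ref{l:corr} gives $w_t$ and $\Psi_t$, with $\|w_t\|_{5N}\lesssim\varepsilon\tau^5$. For every real $t$, the pair $v=v_t+w_t$, $\Theta=\Psi_t\circ\Phi^{-u_t}$ satisfies the required estimates. Write $s_t=s^v$, so that $|s_t-s|\lesssim\varepsilon$.

\emph{Step 2: these solutions are tables.} Let $t$ be real. Group the cylinders of depth $10N$ into classes $Y$, each consisting of a cylinder and its reverse. On a class, $v$ is a single function $v_Y$. The sets $s(Y)$ are $\delta$ apart. Choose a cutoff $\chi_Y$ equal to $1$ on the $\delta/4$-neighborhood of $s(Y)$, supported in its $\delta/3$-neighborhood, with $\|\chi_Y\|_{C^k}\le C_k\delta^{-k}$. Then
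\[
g_t=g+\sum_Y\chi_Yv_Y
\]
satisfies $\|g_t-g\|_{C^k}\lesssim\delta^{-k}\varepsilon$, which is at most $\rho$. It equals $g_\omega+v_\omega$ on the $\delta/8$-neighborhood of $s_t(\omega)$. So the sequence $s_t(T^i\omega)$ is critical for the length in $g_t$, and it is close to a non-grazing orbit of $g$. It is therefore the billiard orbit of $g_t$ with itinerary $\omega$.

\emph{Step 3: motion of the bouncing points.} The positions of the points $\Phi^{-u_t}_\omega(x(\omega))$ equal $s(\omega)+V_{u_t}(\omega)$ up to an error $\lesssim\varepsilon^2$. They solve the orbit equations of $H_t$ with error $\lesssim\varepsilon^2$, hence those of $h^{v_t+w_t}$ with error $\lesssim\varepsilon\tau^5$. By shadowing,
\[
|s_t(\omega)-s(\omega)-V_{u_t}(\omega)|\lesssim\varepsilon\tau^5 .
\]
The function inside the modulus is holomorphic in $t$. On the real cube $|t_Z|\le\varepsilon$, Cauchy's estimate gives
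\begin{equation}\label{e:speed}
|\partial_{t_Z}s_t(\omega)-V_{u_Z}(\omega)|\lesssim\tau^5 .
\end{equation}

\emph{Step 4: choice of $t$.} Let $J=10KN$, so that $\tau=\theta^{c_0J}$, and take a $J$-distinct pair. If $|s(\omega)-s(\omega')|\ge\min(\delta,\tau^3)$, then $|\Delta_t|>3\tilde\delta$ for all $t$, because $|s_t-s|\lesssim\varepsilon$.

Otherwise the pair is not $10N$-distinct. Replacing $\omega'$ by $\bar\omega'$ if needed, both sequences lie in one cylinder $Z$ of depth $4N$. Apply \eqref{e:low} to $(\omega,\omega')$ and to $(\omega,\bar\omega')$. Since the positions differ by less than $\tau^3$, we get $|r(\omega)\mp r(\omega')|\ge\tau$. By \eqref{e:tilt} and \eqref{e:speed},
\[
|\partial_{t_Z}\Delta_t|\ge\tau^2-\rho^{-c}\tau^3\ge\tau^3,
\]
for some $c=c(\cV)$. Finally $\tilde\delta\le\theta^J$ and $\tilde\delta^{1-\beta}=\varepsilon^3\ll\varepsilon\tau^3$. Lemma \ref{l:excl} gives $t$ such that $\tilde g=g_t$ is $(J,\tilde\delta)$-separated. By Step 2, it is $(KN,\tilde\delta)$-regular.
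\end{proof}

Write $\delta=\rho^\kappa$ and $\tilde\delta=(\rho^K)^{\tilde\kappa}$, and put $\kappa_*=600c_0/(1-\beta)$. Since $C_1$ is large, \eqref{e:par} gives
\begin{equation}\label{e:kappa}
\tilde\kappa=\frac3{1-\beta}\Big(\frac{(k+1)\kappa}K+50c_0\Big)\le\frac\kappa2+\frac{\kappa_*}4 .
\end{equation}
So the condition $\kappa\le\kappa_*$ is preserved. From any initial $\kappa$, it is reached after finitely many steps.

\section{Consequences on the Marked Length Spectrum}\label{s:end}

\subsection{Proof of Theorem \ref{t:main}}\

\emph{Step 1: a well separated table near $g^0$.} Fix $k\geq5$. Approximate $g^0$ in $C^k$ by trigonometric polynomials, and then choose $N$ large. By Lemma \ref{l:qual}, a further arbitrarily small trigonometric perturbation is $(N,\delta)$-regular for some $\delta>0$, with $g_\omega=g$.

Apply Proposition \ref{p:step} repeatedly with this $k$, each time taking $H=h$ and $v^0=0$. By \eqref{e:kappa}, we reach a table $g_*$ which is $(N_0,\theta^{\kappa_*N_0})$-regular, with $N_0$ as large as we wish. The total change in $C^k$ is at most $2\theta^N$. So $g_*$ is as close to $g^0$ as we wish. From now on, $s_A$ and $s_B$ refer to $g_*$.

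Let $g^\sharp$ be a table near $g_*$, and let $\hat g$ be a real formal series at $s_A$ with the same $1$-jet as $g_*$. We will construct a table isospectral to $g^\sharp$ whose Taylor series at $s_A$ is $\hat g$.

\emph{Step 2: approximating the data.} When $\delta=\rho^{\kappa_*}$, we have $\varepsilon^2=\rho^{E(k)}$ with $E(k)=2(k+1)\kappa_*+100c_0K(k)$. Fix integers
\[
d(k)\ge K(k)\big(E(k+1)+7\big)+c_2,
\]
increasing in $k$, where $c_2=c_2(\cV)$ is large. Take integers $k_j\to\infty$ with $k_0=5$ and $k_{j+1}-k_j\in\{0,1\}$. Put
\[
N_{j+1}=K(k_j)N_j,\qquad\rho_j=\theta^{N_j},\qquad d_j=d(k_j).
\]
We take $N_0$ large and let $k_j$ grow slowly, so that $N_j$ always exceeds the threshold of Proposition \ref{p:step} for $k=k_j$, $M=d_j$.

Let $\hat g_j$ be the truncation of $\hat g$ at degree $d_j$. In each cylinder $Z$ of depth $3N_j$ choose a base sequence $\omega_Z$, independently of $g^\sharp$, so that $s^\sharp(\omega_{\bar Z})=s^\sharp(\omega_Z)$. For $\omega\in Z$, let $g^\sharp_{j,\omega}$ be the Taylor polynomial of $g^\sharp$ of degree $d_j$ at $s^\sharp(\omega_Z)$. Let $G_j$ be the length function defined by this symmetric family.

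We claim that there are a neighborhood $\mathcal U$ of $g_*$ and a neighborhood $\mathcal W$ of its $d_0$-jet at $s_A$ with the following property. If $g^\sharp\in\mathcal U$, if the $d_0$-jet of $\hat g$ is in $\mathcal W$, and if $k_j$ grows slowly enough, then $|x^\sharp-x_*|\le\rho_0^7$ and
\begin{align}
|g^\sharp_{0,\omega}-g_{*,\omega}|&\le\rho_0^{d_0},&|g^\sharp_{j+1,\omega}-g^\sharp_{j,\omega}|&\le\rho_j^{d_j},\label{e:app}\\
|\hat g_0-g_{*,\alpha}|&\le\rho_0^{d_0},&|\hat g_{j+1}-\hat g_j|&\le\rho_{j+1}^{d_j}.\label{e:app2}
\end{align}
In \eqref{e:app} the domains are the complex discs around $s^\sharp(\omega)$ of radii $4\rho_0^2$ and $4\rho_j^2$. In \eqref{e:app2} they are the discs around $s_A$ of radii $4\rho_0^2$ and $4\rho_{j+1}^2$.

First keep $k_j=5$. If $g^\sharp=g_*$ and $\hat g$ is its Taylor series, all these polynomials are Taylor polynomials of the $g_{*,\omega}$, which are holomorphic on discs of radius $\rho_0$. The errors are then $O((\rho_j^2/\rho_0)^{d_0+1})$, so the inequalities are strict. Any finite number of them persists for nearby data. On the other hand, Taylor's formula always gives
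\[
|g^\sharp_{j+1,\omega}-g^\sharp_{j,\omega}|\le C(d_{j+1})\,\|g^\sharp\|_{C^{d_{j+1}+1}}\,\rho_j^{2d_j+2}.
\]
This settles all large $j$, uniformly in a bounded $C^{d_0+1}$ neighborhood of $g_*$. It also allows us to increase $k_j$, provided that we wait each time until $\rho_j$ is small enough. The same waiting gives the last inequality in \eqref{e:app2}, whose left side vanishes when $k_{j+1}=k_j$. This proves the claim.

Summing \eqref{e:app} and using Cauchy's estimates, we obtain two more facts. The $G_j$ have uniformly bounded second derivatives on the polydiscs used below. Also, the $2$-jets of $g^\sharp_{j,\omega}$ and $g^\sharp$ at $s^\sharp(\omega)$ differ by $\lesssim\rho_j^{d_j}$, where $\lesssim$ now refers to $\rho_j$.

\emph{Step 3: the iteration.} We construct tables $g_j$, with length functions $h_j$ and trapped points $x_j(\omega)$, and real symmetric conjugacies $\Phi_j$, such that:
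\begin{itemize}
\item[(i)] $g_j$ is $(N_j,\rho_j^{\kappa_*})$-regular, and its orbit $(12)$ has parameters $s_A,s_B$. For $j\ge1$, $g_{j,\alpha}=\hat g_{j-1}$.
\item[(ii)] $\Phi_{j,\omega}$ depends only on the symbols in $[-N_j,N_j]$. It is holomorphic on the polydisc of radius $\rho_j$ around $x^\sharp(\omega)$, and $|\Phi_{j,\omega}(x^\sharp(\omega))-x_j(\omega)|\le\rho_j^7$.
\item[(iii)] $H_j:=(\Phi_j)_*G_j$ satisfies $\|H_j-h_j\|_{2N_j}\le\frac12\rho_j^{E(k_j)}$.
\end{itemize}
By Step 2, we can start from $g_0=g_*$ and $\Phi_0=\mathrm{id}$.

Given stage $j$, let $v^0=\hat g_j-g_{j,\alpha}$ on the cylinder of depth $4N_j$ around $\alpha$, and $v^0=0$ elsewhere. By \eqref{e:app2}, $\|v^0\|_{2N_j}\le\frac12\rho_j^{E(k_j)}$. Apply Proposition \ref{p:step} to $g_j,H_j,v^0$, with $k=k_j$ and $M=d_j$. Put $g_{j+1}=\tilde g$ and $\Phi_{j+1}=\Theta\circ\Phi_j$.

The parameters of the orbit $(12)$ are characterized by $s_B=s_A+\pi$ and $g'(s_A)+g'(s_B)=0$. They are preserved, since $v-v^0$ is neutral and $v^0_\alpha$ has zero $1$-jet. Together with \eqref{e:kappa}, this gives (i).

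The conjugacy $\Phi_{j+1}$ is defined on the polydiscs of radius $\rho_j^6\ge\rho_{j+1}$. The $C^1$ distances of the successive $\Theta$ to the identity have a small sum, so all $\Phi_j$ stay $C^1$-close to the identity.

The pair $(x^\sharp(\omega),x^\sharp(T\omega))$ is at distance $\lesssim\rho_j^{d_j}$ from the graph of $G_j$. Its image under $\Phi_{j+1}$ is thus at distance $\lesssim\rho_j^{d_j}$ from the graph of $\Theta_*H_j$, and hence from that of $h_{j+1}$. This image is within $\rho_j^6$ of $(x_j(\omega),x_j(T\omega))$. By shadowing,
\[
|\Phi_{j+1,\omega}(x^\sharp(\omega))-x_{j+1}(\omega)|\lesssim\rho_j^{d_j},
\]
which gives (ii).

Integrate \eqref{e:var} along the segment from $G_j$ to $G_{j+1}$. By \eqref{e:app}, $H_{j+1}$ differs by $\lesssim\rho_j^{d_j}$ from $(\Phi_{j+1})_*G_j=\Theta_*H_j$, on the polydiscs of radius $\rho_{j+1}^2$. Hence $\|H_{j+1}-h_{j+1}\|_{2N_{j+1}}\lesssim\rho_j^{d_j}$. The choice of $d(k)$ gives (iii).

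\emph{Step 4: the limit.} Since $\|g_{j+1}-g_j\|_{C^{k_j}}\le\rho_j$ and $k_j\to\infty$, the tables $g_j$ converge in $C^\infty$ to a table $g_\infty\in\cV$. By (i), its orbit $(12)$ bounces at $s_A$, and its Taylor series there is $\hat g$.

Let $\omega$ be periodic. Sum \eqref{e:push}, for $\Phi_j$ and $G_j$, over one period of its orbit in $g^\sharp$. The functions $X_\omega$ are uniformly Lipschitz, so their contributions telescope up to $o(1)$. The terms $G_j$ add up to $\cL_{g^\sharp}(\omega)+o(1)$. By (ii) and (iii), the terms $H_j$ add up to $\cL_{g_j}(\omega)+o(1)$. Letting $j\to\infty$, we get
\[
\cL_{g_\infty}(\omega)=\cL_{g^\sharp}(\omega).
\]

Fix the $1$-jet of $g$ at $s_A$, and recall that $R=g+g''$. The derivatives of $g$ of orders $2,\dots,i+2$ then correspond homeomorphically to $\cK(A),\dots,\cK^{(i)}(A)$. So we have realized every Taylor series of the curvature whose $(d_0-2)$-jet lies in a fixed open neighborhood of that of $g_*$. Shrink $\mathcal U$ to an open set such that this neighborhood contains the corresponding jet of every $g^\sharp\in\mathcal U$. Then all tables in $\mathcal U$ have the required property. The union $\mathbf B^*$ of these sets $\mathcal U$ is open, and it is dense by Step 1. \qed

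\subsection{Period two orbits}\label{s:two}

\begin{proof}[Proof of Proposition \ref{p:asym}]
Center the coordinates at the two periodic points. Near either of them, let
\[
W(s)=\sum_{k\ge0}\big(h(s_k,s_{k+1})-\ell\big),
\]
the sum being taken along the forward orbit on the local stable manifold with $s_0=s$. This manifold is the graph $r=-W'(s)$. By reversibility, the local unstable manifold is $r=W'(s)$. They are transverse and $W\geq0$, so $\mu:=W''(0)>0$. Both $W$ and $\mu$ depend on the obstacle.

Let $(x_k)$ be the homoclinic orbit $\dots21232121\dots$, with $x_0$ the perpendicular bounce on $\obs_3$. Write $x_{n+1}=(y,-W'(y))$. Let $V_n(s)$ be the length of the ray which leaves $\obs_3$ perpendicularly, follows the same obstacles for $n+1$ steps, and ends at $s$. The graph $r=V_n'(s)$ is part of the image of the wave front $\{r=0\}$ under $F^{n+1}$. By the inclination lemma, it approaches the local unstable manifold in $C^1$. Thus $V_n''=\mu+o(1)$ for $s\to0$ and $n\to\infty$, while $V_n'(y)=-W'(y)$. It follows that
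\[
V_n(y)-\min V_n\sim\tfrac12\mu y^2\sim W(y).
\]
The ray realizing this local minimum is perpendicular at both ends, so $\cL(32(12)^n)=2\min V_n$. The number $\cL^\infty:=2(V_n(y)+W(y)-(n+1)\ell)$ does not depend on $n$. Therefore
\[
\cL(32(12)^n)-(n+1)\cL(12)-\cL^\infty\sim-2\mu y^2\sim-D_{n+1},
\]
where $D_k:=|\det(x_k,Ix_k)|$.

Let $L,L'$ be the differentials of $F$ at the two periodic points. They have determinant one and $IL=L'^{-1}I$, so $\det(Lx,ILx)=\det(L'Lx,Ix)$. The point $x_k$ is within $O(|x_k|^2)$ of the stable line, and $D_k$ is comparable to $|x_k|^2$. Hence $D_{k+1}=\lambda D_k(1+O(|x_k|))$. Since $\sum|x_k|<\infty$, the sequence $D_k\lambda^{-k}$ has a positive limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hyp}]
The spectrum determines $\ell$, and it determines $\lambda$ by Proposition \ref{p:asym}. The trace of $DF^2$ at the orbit $(12)$ is
\[
\lambda+\lambda^{-1}=4(1+\ell\cK(A))(1+\ell\cK(B))-2 .
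\]
So the pair of curvatures of any isospectral table lies on \eqref{e:hyp}. Conversely, Theorem \ref{t:main} realizes every nearby value of the first coordinate, and the second is then determined by \eqref{e:hyp}.

Finally, $(A,B)$ is the closest pair of trapped bouncing points on $\obs_1$ and $\obs_2$, and the bouncing points of the homoclinic orbit accumulate at $A$. The labelled set of trapped bouncing points therefore determines $\cK(A)$. Different values of $\cK(A)$ give non-isometric sets.
\end{proof}

\end{document}
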